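# Non-minimizing standing waves are unstable: a converse Lagrange–Dirichlet theorem for analytic energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive standing wave of the nonlinear Schrödinger equation on a metric graph with Kirchhoff, δ or attractive δ′ vertices is orbitally unstable whenever it is not a local minimizer of the energy at fixed mass. No nondegeneracy is assumed, and every power $p>1$ is allowed. The same principle holds for Schrödinger and wave equations with analytic energy. In finite dimensions the argument proves Palamodov's total instability conjecture, for every analytic potential and every kinetic metric. As an application, we determine all stable positive standing waves on the δ′ star graph for $1<p\le5$.

## 1. Introduction

### 1.1 What was known

A standing wave that strictly minimizes the energy locally, at fixed mass and modulo phase, is orbitally stable [CL, GSS]. This is the Lagrange–Dirichlet principle. The classical converse results [GSS, Gr] need a negative direction of the constrained Hessian. When there is none, instability has been proved for one degenerate direction [CP, Oh, Ma], and for particular waves with an explicit cubic term, such as the half-soliton on a star graph [KP]. We know of no general result for an arbitrary degeneracy.

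The study of the δ′ star graph by Angulo Pava and Muñoz [AM], which extends [AN, AG, Go], shows these limits. For $p=3$ their method leaves three threshold frequencies undecided. For $p\le2$ it gives only spectral instability. For general $p$ they treat high frequencies and conjecture the rest.

The obstacle is already present in finite dimensions. Whether a non-minimum critical point of an analytic potential must be unstable is a question of Lyapunov, and is Arnold's Problem 1971-4 [Ar]. Palamodov [Pa] stated the stronger property of *total instability*: all motions of lower energy leave a fixed neighbourhood. His proof is incomplete (see [BP]). Another proof was announced in the preprint [B1], but the later paper [BP] lists the conjecture as open, and [B2] proves it for generic potentials.

Most recently, Yuan [Y] solved Arnold's problem for $\ddot x=-\nabla U(x)$ in $\mathbb R^n$ by constructing one asymptotic orbit. He states that his result gives neither total instability nor general kinetic metrics. We use none of these works.

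### 1.2 Results

Let $X\subset H$ be real Hilbert spaces with continuous dense embedding. Regard $X_{\mathbb C}=X\oplus iX$ as a real space with norm $\|\cdot\|$. Write $\langle\cdot,\cdot\rangle$ for the real scalar product of $H_{\mathbb C}$ and for the induced duality. Put $M(u)=\frac12\langle u,u\rangle$, and let $E\in C^2(X_{\mathbb C})$ satisfy $E(e^{i\theta}u)=E(\bar u)=E(u)$. A *solution* of

$$i\dot u=E'(u)$$

is a function in $C(I;X_{\mathbb C})\cap C^1(I;X_{\mathbb C}^*)$ that satisfies the equation and conserves $E$ and $M$. When speaking of stability we assume local solvability with the usual blow-up alternative.

A *standing wave* is $\phi\in X\setminus\{0\}$ with $E'(\phi)+\omega\phi=0$. It is *orbitally stable* if solutions starting close enough to $\phi$ are global and stay arbitrarily close to the orbit $\{e^{i\theta}\phi\}$. The Hessian of $E+\omega M$ at $\phi$, evaluated on $a+ib$, has the form $\langle L_+a,a\rangle+\langle L_-b,b\rangle$. Put $Y=\{a\in X:\langle a,\phi\rangle=0\}$. We assume:

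**(S)** $L_+$ is coercive plus compact, and $L_-$ is coercive on $Y$.

We also assume one of the following.

**(A)** $E$ is real analytic near $\phi$.

**(G)** We are on a metric graph with finitely many edges, each a bounded interval or a half-line, and $H=L^2$. The space $X$ consists of the edgewise $H^1$ functions whose vector $\underline u$ of endpoint values lies in a given real subspace. For some $p>1$ and some real symmetric matrix $\mathsf B$,

$$E(u)=\tfrac12\int|u'|^2+\tfrac12\langle \mathsf B\underline u,\underline u\rangle-\tfrac1{p+1}\int|u|^{p+1}.$$

Finally, $\phi>0$ on every closed edge.

For example, (S) and (A) hold for positive waves of the cubic equation in dimension at most three, on a bounded domain or with a trapping potential.

In case (G), both $L_\pm$ are coercive plus compact, since $\omega>0$ if there is a half-line. If the graph is connected and its vertices are Kirchhoff, δ or attractive δ′, then (S) is automatic. Indeed, a δ′ vertex of strength $Z<0$ contributes $\frac1{2Z}|\sum u_j(0)|^2$ to $E$, and integration by parts gives

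$$\langle L_-(f\phi),f\phi\rangle=\int\phi^2f'^2+\sum_{\delta'\text{ vertices}}\frac1{|Z|}\sum_{i<j}\phi_i(0)\phi_j(0)\,\big(f_i(0)-f_j(0)\big)^2 .$$

**Theorem 1.** *Assume (S), and (A) or (G). There is $\delta>0$ such that no solution with $M(u)=M(\phi)$ and $E(u)=E(\phi)-e$, $e>0$, stays within distance $\delta$ of the orbit of $\phi$ throughout a closed time interval of length $\pi/\sqrt e$. Consequently:*

1. *If $\phi$ is not a local minimizer of $E$ at fixed mass, it is orbitally unstable.*
2. *If $\phi$ is isolated among the real standing waves of its mass, it is orbitally stable if and only if it is a local minimizer at fixed mass.*

**Theorem 2.**

*(a) Let $U$ be real analytic near $0\in\mathbb R^n$ with $U(0)=0$, and let $A(x)$ be a $C^2$ field of positive definite matrices. There is $r>0$ such that no motion of the Hamiltonian $\frac12y\cdot A(x)y+U(x)$ with energy $-e<0$ stays in $|x|<r$ for time $\pi/\sqrt e$.*

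*(b) Let $\mathcal U:X\to\mathbb R$ be real analytic near a critical point $\phi$, with $\mathcal U''(\phi)$ coercive plus compact. There is $\delta>0$ such that no energy-conserving solution $(u,\dot u)\in C(I;X\times H)$ of $\ddot u=-\mathcal U'(u)$ with energy $\mathcal U(\phi)-e$, $e>0$, keeps $\|u-\phi\|<\delta$ for time $\pi/\sqrt e$.*

*In both cases, a critical point that is not a local minimum is totally unstable, and hence Lyapunov unstable.*

Now consider $N\ge2$ half-lines joined at a δ′ vertex with $Z<0$. Up to permuting the edges, the positive standing waves form $N+1$ branches $\Theta_{n,\tau}$, $\tau>0$, together with their common endpoint $\Theta_*$ at $\tau=0$ (see Section 5). Here $n\in\{0,\dots,N\}$ counts the edges with $\phi_j''(0)<0$. The wave $\Theta_*$ is symmetric, with frequency $\frac{p+1}{p-1}\frac{N^2}{Z^2}$.

**Theorem 3.** *Let $1<p\le5$. The mass of $\Theta_{1,\tau}$ has a unique minimum point $\tau^\sharp\ge0$, which is positive exactly when $N\ge3$. The orbitally stable positive standing waves are precisely:*

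- *$\Theta_{0,\tau}$ for $\tau>0$;*
- *$\Theta_{1,\tau}$ for $\tau>\tau^\sharp$;*
- *$\Theta_*$ when $N=2$.*

This establishes the picture conjectured in [AM] for $1<p\le5$. It also decides their three thresholds: all are unstable when $N\ge3$.

We do not treat non-strict local minimizers. They are the only case in which Theorems 1 and 2 leave stability undecided.

**Method and credit.** We use a virial function $V(x)\cdot y$, an idea going back to Chetaev. Palamodov proposed building $V$ by resolution of singularities. The new idea is to resolve singularities on the space of *$m$-point configurations*. This gives the required field on every $m$-point set. The Fefferman–Shvartsman finiteness principle and an anisotropic mollification then produce a single field. The convex sets $\sigma(x)$ below are modelled on those in Fefferman's work on Whitney's extension problem.

## 2. A logarithmic Euler field

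**Theorem 4.** *Let $U$ be real analytic near $0\in\mathbb R^n$ with $U(0)=0$, and put $\ell=\log(1/|U|)$. There are $r,C>0$ and a $C^1$ vector field $V$ on $\{|x|<r,\ U(x)\ne0\}$ such that*

$$|V|\le1,\qquad |V\cdot\nabla U-\ell U|\le C|U|,\qquad \|DV\|\le \ell+C,\qquad \xi\cdot DV\xi\ge0\quad(\xi\in\mathbb R^n).$$

We quote two theorems.

**Resolution** (Hironaka; see [BM, Theorem 4.4]). *Let $f\not\equiv0$ be real analytic on a connected neighbourhood of a compact set in $\mathbb R^d$. The compact set is covered by the images of $[-1,1]^d$ under finitely many analytic maps $\Psi$, each defined near that cube, such that $f\circ\Psi$ is a monomial times a nowhere vanishing analytic function.*

**Finiteness** ([FS, Theorem 1.1]). *There is $\gamma=\gamma(n)\ge1$ with the following property. Assign a nonempty compact convex subset of $\mathbb R^n$ to each point of a metric space. If every set of at most $2^n$ points admits a 1-Lipschitz selection, then the whole space admits a $\gamma$-Lipschitz selection.*

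We may assume $U\not\equiv0$. Fix a closed ball $B$, centred at $0$, near which $U$ is analytic. Let $D=\{x\in\operatorname{int}B:U(x)\ne0\}$; this set has full measure in $B$. Let $\mathbb B$ be the closed unit ball. For a scalar or vector $z$, put

$$\Omega(z)=z\log(1/|z|),\qquad \Omega(0)=0.$$

In this section $c,C>0$ depend only on $U$, $B$ and $n$.

### Step 1. The field on finite sets

**Lemma 5.** *For every $m$ there is $C_m$ such that each $S\subset B$ with at most $m$ points carries a map $v^S=v:S\to\mathbb R^n$ satisfying, for $x,y\in S$,*

$$\begin{gathered}|v(x)-\Omega(x)|\le C_m|x|,\qquad |v(x)\cdot\nabla U(x)-\Omega(U(x))|\le C_m|U(x)|,\\ |v(y)-v(x)-\Omega(y-x)|\le C_m|y-x|.\end{gathered}\tag{1}$$

*Proof.* It suffices to treat $S=\{x_1,\dots,x_m\}$ with exactly $m$ points. Near $B^m$ consider the following analytic functions $h$ of $(x_1,\dots,x_m)$: the components of each $x_i$, the components of each $x_i-x_j$ with $i<j$, and the functions $U(x_i)$. Apply Resolution to their product. Each factor then also has the form $h\circ\Psi=z^\nu a(z)$, with $a$ nowhere zero.

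Write $(x_1,\dots,x_m)=\Psi(z)$, put $\zeta=(\Omega(z_1),\dots,\Omega(z_{nm}))$, and define

$$(v(x_1),\dots,v(x_m))=D\Psi(z)\zeta .$$

The derivative of $h$ along this vector is $\zeta\cdot\nabla(z^\nu a)$. It vanishes if $h=0$. Otherwise it equals

$$h\,\Big(\log\frac1{|z^\nu|}+\frac{\zeta\cdot\nabla a}{a}\Big)=\Omega(h)+O(|h|),$$

uniformly on the finitely many cubes. Finally, applying $\Omega$ to a vector $w$ componentwise differs from $\Omega(w)$ by $O(|w|)$. ∎

### Step 2. The ambiguity in the finite fields

Let

$$K(x)=\{w\in\mathbb R^n:\ |w|\le|x|,\ |w\cdot\nabla U(x)|\le|U(x)|\}.$$

For $S\subset B$, let $\mathcal A(S)$ be the set of 1-Lipschitz maps $W:S\to\mathbb R^n$ with $W(x)\in K(x)$ for all $x\in S$. Two solutions of (1) differ by an element of $2C_m\mathcal A(S)$. For $x\in S$ put

$$\sigma(x;S)=\{W(x):W\in\mathcal A(S)\},\qquad \sigma(x)=\sigma(x;B).$$

These sets are compact, convex and symmetric, and they shrink as $S$ grows. For every unit vector $\xi$, the field $cU\xi$ lies in $\mathcal A(B)$. Hence

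$$c|U(x)|\,\mathbb B\subset\sigma(x)\subset K(x),\qquad \sigma(y)\subset\sigma(x)+|y-x|\,\mathbb B. \tag{2}$$

**Lemma 6.** *For each $x\in D$ there is a set $S_x\ni x$, of cardinality bounded in terms of $n$, with $\sigma(x;S_x)\subset3\gamma\,\sigma(x)$.*

*Proof.* Suppose $w\in\sigma(x;S)$ for every $S\ni x$ with at most $2^n+1$ points. Apply Finiteness to the sets $\{w\}$ at $x$ and $K(y)$ at $y\neq x$. Dividing the selection by $\gamma$ shows that $w\in\gamma\sigma(x)$.

Use the norm whose unit ball is $\sigma(x)$. Choose a 1-net $w_1,\dots,w_J$ in the sphere of radius $3\gamma$, with $J\le(6\gamma+1)^n$. By the previous paragraph there are sets $S_i\ni x$, each with at most $2^n+1$ points, such that $w_i/2\notin\sigma(x;S_i)$. Put $S_x=\bigcup S_i$.

If the claim failed, $\sigma(x;S_x)$ would contain a vector $w$ of norm $3\gamma$. Choose $i$ with $w_i-w\in\sigma(x)$. Then $w_i/2=\frac12w+\frac12(w_i-w)\in\sigma(x;S_i)$, a contradiction. ∎

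### Step 3. A rough global field

For $x\in D$ define $g(x)=v^{S_x}(x)$. Then

$$|g(x)-\Omega(x)|\le C|x|,\qquad |g\cdot\nabla U-\ell U|\le C|U|. \tag{3}$$

Given $x,y\in D$, let $v=v^{S_x\cup S_y}$. On $S_x$ we have $v-v^{S_x}\in C\mathcal A(S_x)$. By Lemma 6, $v(x)-g(x)\in C\sigma(x)$, and similarly at $y$. Now (1) and (2) give

$$g(y)-g(x)-\Omega(y-x)\in C\big(\sigma(x)+|y-x|\,\mathbb B\big). \tag{4}$$

Properties (3) and (4) survive, with larger constants, if each $g(x)$ is changed by an element of $C\sigma(x)$. We use this to make $g$ measurable. Fix a dense sequence in $D$, and replace $g(x)$ by $g(y)$, where $y$ is the first term with $|y-x|+|\Omega(y-x)|\le|U(x)|$. By (2) and (4) this is a permitted change. So we may assume that $g$ is bounded and Borel.

### Step 4. Ellipsoids comparable to $\sigma(x)$

**Lemma 7.** *There is a smooth field $\Lambda$ of positive definite symmetric matrices on $D$ such that $|D\Lambda|\le C$ and*

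$$c\,\Lambda(x)\mathbb B\subset\sigma(x)\subset C\,\Lambda(x)\mathbb B .$$

*Proof.* Let $h_x$ be the support function of $\sigma(x)$, and put

$$\lambda_i(x)=\max_{\dim F=i}\ \min_{\xi\in F,\,|\xi|=1}h_x(\xi),\qquad 1\le i\le n .$$

By (2), each $\lambda_i$ is 1-Lipschitz and positive on $D$. John's theorem gives a centred ellipsoid with $\mathcal E(x)\subset\sigma(x)\subset\sqrt n\,\mathcal E(x)$. Its $i$-th largest semiaxis lies in $[\lambda_i/\sqrt n,\lambda_i]$.

Fix $i$ and put $r_a=\lambda_i(a)/(4n)$. By Vitali's lemma, choose points $a\in D$ so that the balls $B(a,r_a)$ cover $D$ and the balls $B(a,r_a/5)$ are disjoint. Since $a\mapsto r_a$ is $\frac14$-Lipschitz, the balls $B(a,2r_a)$ have bounded overlap.

For each chosen $a$ there are $W_1,\dots,W_i\in\mathcal A(B)$ whose values at $a$ are orthogonal and have length $\lambda_i(a)/\sqrt n$. On $B(a,r_a)$, the matrix with columns $W_1,\dots,W_i$ has $i$-th singular value at least $3\lambda_i(a)/(4\sqrt n)$. Multiply these fields by a $1/r_a$-Lipschitz cutoff with values in $[0,1]$, equal to 1 on $B(a,r_a)$ and to 0 off $B(a,2r_a)$. The products lie in $C\mathcal A(B)$, because $|W_j|\le Cr_a$ on the larger ball.

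List all these products, for all $i$ and $a$, as $T_\nu$. Boundedly many are nonzero at each point. Define

$$\Lambda=\Big(\sum_\nu T_\nu T_\nu^{\mathsf T}\Big)^{1/2}.$$

Then $|\Lambda(x)\xi|\le Ch_x(\xi)$, so $\Lambda\mathbb B\subset C\sigma\subset C\mathcal E$. The $i$-th largest eigenvalue of $\Lambda$ is at least $c\lambda_i$, so $\operatorname{vol}(\Lambda\mathbb B)\ge c\operatorname{vol}\mathcal E$. For centred ellipsoids these two facts imply $\mathcal E\subset C\Lambda\mathbb B$. This proves the inclusions.

The field $\Lambda$ is locally Lipschitz on $D$. Differentiate $\Lambda^2=\sum T_\nu T_\nu^{\mathsf T}$ in a unit direction, and use an orthonormal eigenbasis $e_j$ of $\Lambda$ with eigenvalues $\mu_j$. Since $\sum_\nu(T_\nu\cdot e_j)^2=\mu_j^2$, Cauchy–Schwarz gives

$$(\mu_i+\mu_j)\,|e_i\cdot\Lambda' e_j|\le C(\mu_i+\mu_j)\quad\text{almost everywhere.}$$

Thus $|D\Lambda|\le C$. Finally, mollify $\Lambda$ using a partition of unity, keeping the derivative bounded and changing $\Lambda$ by less than half its least eigenvalue. This changes $|\Lambda\xi|$ by a factor of at most 2. ∎

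### Step 5. Mollifying each component at its own scale

By (2) and Lemma 7, the eigenvalues of $\Lambda(x)$ satisfy

$$c|U(x)|\le\mu_j\le C|x|. \tag{5}$$

Let $\varphi$ be a smooth even probability density supported in $\mathbb B$, and set

$$G(x,s)=\int\varphi(z)\,g(x+sz)\,dz .$$

This is smooth for small $|x|$ and small $s>0$.

Fix $x\in D$ near 0, with eigenpairs $(\mu_j,e_j)$ of $\Lambda(x)$. By (4) and Lemma 7,

$$e_j\cdot g(y)=e_j\cdot\big(g(x)+\Omega(y-x)\big)+O(\mu_j+|y-x|).$$

Integrate this against the mollifying kernel and its derivatives. The map $\Omega$ is odd, and $\Omega(z)=z\log(1/s)+O(s)$ for $|z|\le s$. Therefore

$$\begin{gathered}|e_j\cdot(G(x,s)-g(x))|\le C(\mu_j+s),\\ |e_j\cdot\partial_sG(x,s)|+\big|e_j^{\mathsf T}\big(D_xG(x,s)-\log(1/s)I\big)\big|\le C(\mu_j+s)/s .\end{gathered}\tag{6}$$

It follows that

$$|e_j\cdot(G(x,s)-G(x,\mu_j))|\le C|s-\mu_j|. \tag{7}$$

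For $s\in[\mu_j/2,2\mu_j]$ this comes from the second line of (6), and otherwise from the first.

Define

$$V(x)=\sum_j\big(e_j\cdot G(x,\mu_j)\big)\,e_j .$$

Equivalently, $V(x)=\sum_kG_k(x,\Lambda(x))\,\mathbf 1_k$. Here $\mathbf 1_k$ is the standard basis, and the scalar function $G_k(x,\cdot)$ acts on $\Lambda(x)$ by functional calculus. So $V$ is well defined and $C^1$.

We compute $DV$ in two parts. With $\Lambda$ frozen, (6) shows that the derivative is

$$\sum_je_je_j^{\mathsf T}D_xG(x,\mu_j)=\log\Lambda^{-1}+O(1).$$

By the Daleckii–Krein formula [Bh, Theorem V.3.3], a variation $\Lambda'$ of $\Lambda$ contributes

$$\sum_{i,j}(e_i\cdot\Lambda'e_j)\,\frac{e_j\cdot\big(G(x,\mu_i)-G(x,\mu_j)\big)}{\mu_i-\mu_j}\;e_i ,$$

where the quotient means a derivative if $\mu_i=\mu_j$. This is $O(1)$ by (7) and Lemma 7. Hence

$$DV=\log\Lambda^{-1}+O(1).$$

By (5), for small $|x|$ we have $\|DV\|\le\ell+C$ and $\xi\cdot DV\xi\ge(\log\frac1{|x|}-C)|\xi|^2\ge0$.

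Finally, the first line of (6) gives $V(x)-g(x)\in C\Lambda(x)\mathbb B\subset CK(x)$. So $V$ satisfies (3), which yields the other two assertions of Theorem 4. ∎

## 3. The escape lemma

The logarithm in Theorem 4 absorbs every error in the force of size $O(|U|)$, however large its constant. This is what makes the passage to infinite dimensions possible.

**Lemma 8.** *Let $U$ be as in Theorem 4 and let $K>0$. There is $r>0$ with the following property. Suppose that $e>0$ and that a $C^1$ curve $(x,y)$ on a compact interval $I$ satisfies $|x|<r$ and*

$$U(x)\le-e,\qquad |y|^2+|\dot y+\nabla U(x)|\le K|U(x)|,\qquad |y|\,|\dot x-y|\le\tfrac12|U(x)| .$$

*Then $|I|<\pi/\sqrt e$.*

*Proof.* Put $F=V(x)\cdot y$, so that $F^2\le K|U|$. Then

$$\begin{aligned}\dot F&=y\cdot DVy+y\cdot DV(\dot x-y)-V\cdot\nabla U+V\cdot(\dot y+\nabla U)\\ &\ge\big(-\tfrac12(\ell+C)+(\ell-C)-K\big)|U| .\end{aligned}$$

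For small $r$, the function $\ell$ is so large that $\dot F\ge(1+K)|U|\ge e+F^2$. Thus $\arctan(F/\sqrt e)$ has derivative at least $\sqrt e$. ∎

**Proof of Theorem 2(a).** A linear canonical change of variables gives $A(0)=I$. Near $0$, energy $-e$ implies $U\le-e$ and $|y|^2\le4|U|$. Hamilton's equations give $\dot x-y=O(|x||y|)$ and $\dot y+\nabla U=O(|y|^2)$. Apply Lemma 8. ∎

## 4. Proof of Theorems 1 and 2(b)

### 4.1 Splitting the Hessian

For $a\in Y$, define $L_-^{-1}a\in Y$ by $\langle L_-L_-^{-1}a,b\rangle=\langle a,b\rangle$ for all $b\in Y$. The form $\beta(a,a')=\langle L_-^{-1}a,a'\rangle$ is bounded and symmetric, and $\beta(a,a)>0$ for $a\ne0$.

For large $\kappa$, the form $\langle L_+\cdot,\cdot\rangle+\kappa\beta$ is coercive on $Y$. Otherwise there would be unit vectors $a_j$ with $\beta(a_j,a_j)\to0$ and $\limsup\langle L_+a_j,a_j\rangle\le0$. They would tend weakly to zero, contradicting (S).

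Use this form as the scalar product of $Y$. Then $L_+$ is represented by a self-adjoint operator whose essential spectrum lies in $(0,\infty)$. Let $\mathcal N$ be its spectral subspace for $(-\infty,0]$, let $k=\dim\mathcal N<\infty$, and let $Y_+$ be the orthogonal complement. These two spaces are orthogonal for both $L_+$ and $\beta$, and $L_+$ is coercive on $Y_+$.

Choose a $\beta$-orthonormal basis $\psi_1,\dots,\psi_k$ of $\mathcal N$, and put $\eta_j^0=L_-^{-1}\psi_j$. Then

$$\langle\psi_i,\eta_j^0\rangle=\delta_{ij},\qquad Y_+=\{a\in Y:\langle a,\eta_j^0\rangle=0\text{ for all }j\}.$$

In case (A), put $\eta_j=\eta_j^0$. In case (G), choose *compactly supported* $\eta_j\in Y$ with $\|\eta_j-\eta_j^0\|\le\varepsilon$. The small number $\varepsilon$ is fixed in §4.4.

### 4.2 The reduced potential

Let $m_0=M(\phi)$. For $(x,m)$ near $(0,m_0)\in\mathbb R^k\times\mathbb R$, we solve

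$$E'(\Phi)+\varpi\Phi=\sum_j\lambda_j\eta_j,\qquad M(\Phi)=m,\qquad\langle\Phi,\eta_j\rangle=x_j \tag{8}$$

for $(\Phi,\varpi,\lambda)\in X\times\mathbb R\times\mathbb R^k$ near $(\phi,\omega,0)$. When $\eta=\eta^0$ the linearization is invertible, by coercivity on $Y_+$. It remains invertible for small $\varepsilon$. So (8) has a unique local $C^1$ solution.

Write $\Phi_j=\partial_{x_j}\Phi$. Since $L_+\psi_j$ annihilates $Y_+$, it lies in the span of $\phi$ and the $\eta_i^0$. Hence $\Phi_j(0,m_0)=\psi_j+O(\varepsilon)$.

Put $U(x,m)=E(\Phi(x,m))-E(\phi)$. From (8),

$$\langle\Phi_j,\Phi\rangle=0,\qquad\langle\Phi_j,\eta_i\rangle=\delta_{ij},\qquad\partial_{x_j}U=\lambda_j .$$

Thus the real standing waves of mass $m$ near $\phi$ correspond exactly to the critical points of $U(\cdot,m)$ near 0. We omit the argument $m$ when $m=m_0$.

**Lemma 9.** *Near $x=0$, the function $U(x)$ is real analytic and $\Phi(x)$ is $C^2$ with values in $X$. For small $w\in X_{\mathbb C}$, the remainder $R=E'(\Phi+w)-E'(\Phi)-E''(\Phi)w$ satisfies $|\langle R,\Phi_j\rangle|\le C\|w\|^2$.*

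*Proof.* In case (A), use the analytic implicit function theorem and Taylor's formula.

In case (G), the first equation of (8) consists of linear vertex conditions and the edgewise equation

$$-\Phi''+\varpi\Phi-|\Phi|^{p-1}\Phi=\sum\lambda_j\eta_j. \tag{9}$$

Choose $s_0$ so that all $\eta_j$ vanish for $s\ge s_0$ on each half-line. There $\Phi$ is a translate of the soliton

$$Q_\varpi(s)=\Big(\tfrac{(p+1)\varpi}{2}\Big)^{1/(p-1)}\operatorname{sech}^{2/(p-1)}\!\big(\tfrac{p-1}{2}\sqrt\varpi\,s\big).$$

Let the finite vector $\zeta$ collect $\varpi$, $\lambda$, these translations, and the Cauchy data at one end of each bounded edge. Every $\zeta$ near its value at $\phi$ determines a positive edgewise solution $u_\zeta$ of (9).

On the compact part of the graph, $u_\zeta$ depends analytically on $\zeta$ in $C^1$, because $u^p$ is analytic for $u>0$. On the tails it is explicit. It is smooth in $\zeta$ with values in $H^1$, it satisfies $|\partial_\zeta u_\zeta|\le C(1+s)u_\zeta$, and its mass and energy are analytic in $\zeta$ by scaling.

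The vertex conditions and the constraints in (8) therefore form a finite analytic system $\mathcal F(\zeta,x)=0$. The family $\Phi(x)$ gives a continuous solution $\zeta(x)$. At $x=0$, a vector in the kernel of $D_\zeta\mathcal F$ produces a vector in the kernel of the linearization of (8). So the variations of $u_\zeta$, $\varpi$ and $\lambda$ vanish, and hence so does that of $\zeta$. The analytic implicit function theorem, applied to a square subsystem, shows that $\zeta(x)$ is analytic. This proves the claims about $U$ and $\Phi$.

For $p\ge2$ we have $|R|\le C|w|^2$ pointwise. For $1<p<2$, homogeneity gives $|R|\le C\Phi^{p-2}|w|^2$, and $\Phi^{p-2}|\Phi_j|\le C(1+s)\Phi^{p-1}$ is bounded. ∎

### 4.3 Coordinates and energy

Let $u$ be within distance $\delta$ of the orbit, with mass $m$. Choose $\theta$ so that $v=e^{-i\theta}u$ has a positive complex scalar product with $\phi$. Put

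$$x_j=\langle v,\eta_j\rangle,\qquad w=a+ib=v-\Phi(x,m).$$

Then $|x|+\|w\|=O(\delta)$, and

$$b\in Y,\qquad\langle a,\eta_j\rangle=0,\qquad\langle a,\Phi\rangle=-M(w). \tag{10}$$

Below, $o(1)$ refers to $\delta\to0$ with $\varepsilon$ fixed. By (10), $a$ is within $(C\varepsilon+o(1))\|w\|$ of $Y_+$. Expand $S=E+\varpi M$ at $\Phi$. The linear term vanishes by (8) and (10). Coercivity gives

$$E(u)-E(\phi)\ge U(x,m)+c_0\|w\|^2, \tag{11}$$

with $c_0>0$ independent of small $\varepsilon$, provided $\delta$ is small enough.

So local minimizers of $E$ at mass $m$ near $\phi$ correspond to local minima of $U(\cdot,m)$. If 0 is a strict local minimum of $U$, then $\phi$ is stable. Indeed, for $m$ near $m_0$ the function $U(\cdot,m)$ is bounded below by a positive constant on a small sphere. By (11) and conservation, $x$ cannot reach that sphere and $w$ stays small.

### 4.4 Dynamics

Let $u(t)$ be a solution of mass $m_0$ and energy $E(\phi)-e$ that stays within distance $\delta$ of the orbit. By (11),

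$$U(x)\le-e,\qquad c_0\|w\|^2\le|U(x)|. \tag{12}$$

In particular $k\ge1$. The functions $\theta$, $x$ and

$$y_j=\langle b,\Phi_j(x)\rangle$$

are $C^1$ in time. With $\rho=\dot\theta-\varpi(x)$, the equation becomes

$$i\dot v=\sum_i\lambda_i\eta_i+S''(\Phi)w+R+\rho v, \tag{13}$$

where $\|R\|_{X^*_{\mathbb C}}=o(1)\|w\|$. We pair (13) with three vectors.

*With $\phi$.* The left side is $-\langle\dot b,\phi\rangle=0$, and $\eta_i\perp\phi$. Hence $\rho=O(\|w\|)$.

*With $i\eta_j$.* We obtain $\dot x_j=\langle L_-b,\eta_j\rangle+o(1)\|w\|$. Also $\langle L_-b,\eta_j^0\rangle=\langle b,\psi_j\rangle$. Therefore

$$|y|\le C_1\|w\|,\qquad|\dot x-y|\le(C_1\varepsilon+o(1))\|w\|, \tag{14}$$

with $C_1$ independent of $\varepsilon$.

*With $\Phi_j$.* Differentiating (8) shows that $S''(\Phi)\Phi_j$ is a bounded linear combination of $\Phi$ and the $\eta_i$. By (10), $\langle S''(\Phi)w,\Phi_j\rangle=O(\|w\|^2)$. Next, $\rho\langle v,\Phi_j\rangle=\rho\langle a,\Phi_j\rangle=O(\|w\|^2)$. With Lemma 9 we get

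$$-\langle\dot b,\Phi_j\rangle=\partial_jU+O(\|w\|^2).$$

Since $\dot x=O(\|w\|)$, it follows that

$$|\dot y+\nabla U(x)|\le C_\varepsilon\|w\|^2. \tag{15}$$

Fix $\varepsilon$ so small that $C_1^2\varepsilon<c_0/4$, and then take $\delta$ small. By (12), (14) and (15), Lemma 8 applies. This proves the main assertion of Theorem 1.

If $\phi$ is not a local minimizer, there are data arbitrarily close to it with the same mass and lower energy. This gives assertion 1. If $\phi$ is a local minimizer and is isolated, then 0 is a local minimum and an isolated critical point of $U$. It is therefore a strict minimum, and §4.3 gives assertion 2. ∎

**Proof of Theorem 2(b).** Repeat §4.1 with $Y=X$, $L_+=\mathcal U''(\phi)$ and $\beta=\langle\cdot,\cdot\rangle$. Define the analytic family $\Phi(x)$ by

$$\mathcal U'(\Phi)=\sum\lambda_j\psi_j,\qquad\langle\Phi-\phi,\psi_j\rangle=x_j,$$

and put $U=\mathcal U(\Phi)-\mathcal U(\phi)$. As before, $\Phi_j(0)=\psi_j$ and $\partial_jU=\lambda_j$.

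Write $u=\Phi(x)+a$ with $a\in Y_+$. Put $y_j=\langle\dot u,\Phi_j\rangle$ and $\nu^2=\|a\|^2+\|\dot u\|_H^2$. Conservation of energy gives $U+c\nu^2\le-e$. We have $\dot x_j=\langle\dot u,\psi_j\rangle=y_j+o(1)\nu$. Since $\mathcal U''(\Phi)\Phi_j$ annihilates $Y_+$, we also have $\dot y_j=-\partial_jU+O(\nu^2)$. Apply Lemma 8. ∎

## 5. The δ′ star graph: proof of Theorem 3

Here (S) and (G) hold, and the Cauchy theory is in [AG, Theorem 3.22]. We identify the local minimizers and apply Theorem 1.

### 5.1 The branches

Put $q=2/(p-1)\ge\frac12$. On each edge, a real standing wave is zero or plus or minus a translate of $Q_\omega$. In particular, real waves near a positive wave are positive.

The vertex conditions are $\phi_1'(0)=\dots=\phi_N'(0)$ and $\sum\phi_j(0)=Z\phi_1'(0)$. For a positive wave put $t_j=-\phi_j'(0)/(\sqrt\omega\,\phi_j(0))\in(0,1)$. As in [AM], the conditions become

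$$g:=t_j^2(1-t_j^2)^q\ \text{ is independent of }j,\qquad \alpha:=\sum_j\frac1{t_j}=|Z|\sqrt\omega .$$

The mass is

$$M=\text{const}\cdot\alpha^{2q-1}h,\qquad h=\sum_j\int_{t_j}^1(1-z^2)^{q-1}\,dz .$$

The function $t^2(1-t^2)^q$ has its maximum $g_*$ at $t_*=(q+1)^{-1/2}$. Write $g=g_*e^{-2\tau}$. For $\tau>0$ there are two roots $a<t_*<b$. The wave $\Theta_{n,\tau}$ has $t_j=a$ on $n$ edges and $t_j=b$ on the others. The value $\tau=0$ gives $\Theta_*$.

Let a dot denote $d/d\tau$, and put $D=1-(q+1)t^2$. Then $\dot t=-t(1-t^2)/D$, so

$$\dot\alpha=\sum_j\frac{1-t_j^2}{t_jD_j},\qquad\dot h=g\sum_j\frac1{t_jD_j},\qquad(q+1)\dot\alpha=\alpha+\frac{q\dot h}{g}. \tag{16}$$

The next lemma gives the two uniqueness assertions to which [AM] reduce their conjecture.

**Lemma 10.** *For $\tau>0$:*

1. *If $n=0$, then $\dot\alpha<0$ and $\dot M<0$.*
2. *If $2n\ge N$, then $\dot\alpha>0$ and $\dot M>0$.*
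3. *If $0<2n<N$, there are $0<\tau_n^*<\tau_n^\sharp$ such that $\dot\alpha$ has the sign of $\tau-\tau_n^*$ and $\dot M$ has the sign of $\tau-\tau_n^\sharp$.*

*Proof.* Case 1 is immediate from (16). For $n\ge1$ put

$$\varrho=\frac{N-n}{n},\qquad\kappa_2=\frac{b|D_b|}{aD_a},\qquad\kappa_1=\kappa_2\,\frac{1-a^2}{1-b^2}>\kappa_2 .$$

Then

$$\dot\alpha=\frac{n(1-a^2)}{aD_a}\Big(1-\frac\varrho{\kappa_1}\Big),\qquad\dot h=\frac{ng}{aD_a}\Big(1-\frac\varrho{\kappa_2}\Big). \tag{17}$$

We claim that $\kappa_2$ increases strictly from 1 to $\infty$. The same then holds for $\kappa_1$.

Put $\xi=1/D$, so that $\xi_a>1$ and $\xi_b<-1/q$. Let $P(\xi)=\xi(\xi-1)(q\xi+1)$, $\Sigma=\xi_a+\xi_b$ and $c=\frac32-\frac1q$. Direct differentiation gives

$$\dot\xi=-\frac{2P(\xi)}{q+1},\qquad\frac{\dot\kappa_2}{\kappa_2}=\frac{2q}{q+1}(\xi_a-\xi_b)(c-\Sigma).$$

Near $D=0$,

$$\log(g/g_*)=-\tfrac{q+1}{2q}\Big(D^2+\tfrac23\big(1-\tfrac1q\big)D^3+O(D^4)\Big).$$

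Hence $\kappa_2(0+)=1$ and $\Sigma(0+)=\frac23(1-\frac1q)<c$.

Suppose that $\Sigma=c$ at some point. Then $\xi_a>\frac32$, and

$$P(\xi_a)+P(\xi_b)=2P(\tfrac c2)+\big(\tfrac52q-1\big)\big(\xi_a-\tfrac c2\big)^2>P(\tfrac32)+P(-\tfrac1q)>0 .$$

So $\dot\Sigma<0$ there, and $\Sigma$ cannot reach $c$ from below. Thus $\dot\kappa_2>0$. Also $\kappa_2\to\infty$, because $a\to0$ and $b\to1$. This proves the claim.

Case 2 now follows from (17), since $\varrho\le1$. In case 3, define $\tau_n^*<\tau'$ by $\kappa_1(\tau_n^*)=\varrho=\kappa_2(\tau')$. We have

$$\dot M/M=(2q-1)\dot\alpha/\alpha+\dot h/h .$$

If $q=\frac12$, take $\tau_n^\sharp=\tau'$. If $q>\frac12$, then $\dot M<0$ on $(0,\tau_n^*]$ and $\dot M>0$ on $[\tau',\infty)$. In between, $\dot M$ has the sign of $(2q-1)T-1$, where

$$T=-\frac{h\dot\alpha}{\alpha\dot h}=\frac h{g\alpha}\cdot(1-a^2)\cdot\frac{1-\varrho/\kappa_1}{\varrho/\kappa_2-1}.$$

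The last two factors are positive and increasing. At a zero of $\dot M$, the logarithmic derivative of the first factor is $2-2q\dot\alpha/\alpha$. This is positive, because $\dot h<0$ and (16) give $\dot\alpha/\alpha<1/(q+1)$. So $\dot T>0$ at every zero of $\dot M$, and there is exactly one zero. ∎

Thus $\tau^\sharp=\tau_1^\sharp$ for $N\ge3$, and $\tau^\sharp=0$ for $N=2$. Each mass is carried by finitely many positive waves, so assertion 2 of Theorem 1 applies to all of them.

### 5.2 Waves decided by the Hessian

On each edge, $-\phi_j'$ is a solution of the linearized equation that is positive on $[0,\infty)$. So $L_+$ is positive on functions vanishing at the vertex. The $L_+$-orthogonal complement of those functions consists of the vectors $(v_j\phi_j'/\phi_j'(0))_j$ with $v\in\mathbb R^N$. On it the quadratic form is

$$\sum_jc_jv_j^2-\frac1{|Z|}\Big(\sum_jv_j\Big)^2,\qquad c_j=-\frac{\phi_j''(0)}{\phi_j'(0)}=-\frac{\sqrt\omega\,D_j}{q\,t_j}. \tag{18}$$

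For $\tau>0$, exactly $n$ of the $c_j$ are negative and the others are positive. The form (18) is a negative rank-one perturbation of its diagonal part. By (16), its determinant is $(\dot\alpha/\alpha)\prod c_j$. So the index and nullity of $L_+$ are

$$(n,0)\ \text{ if }\dot\alpha>0,\qquad(n,1)\ \text{ if }\dot\alpha=0,\qquad(n+1,0)\ \text{ if }\dot\alpha<0 .$$

If the index is at least 2, then $L_+$ has a negative direction in $Y$, and the wave is not a local minimizer.

Suppose the index is 1 and the nullity is 0. Since $L_+\partial_\omega\phi=-\phi$, the space $Y$ is the $L_+$-orthogonal complement of $\partial_\omega\phi$, and $\langle L_+\partial_\omega\phi,\partial_\omega\phi\rangle=-dM/d\omega$. So the wave is a strict local minimizer if $dM/d\omega>0$, and is not a local minimizer if $dM/d\omega<0$.

By Lemma 10, the waves $\Theta_{0,\tau}$, and $\Theta_{1,\tau}$ for $\tau>\tau^\sharp$, are local minimizers. No other wave is, except possibly $\Theta_*$ and, for $N\ge3$, the waves $\Theta_{1,\tau_1^*}$ and $\Theta_{1,\tau^\sharp}$.

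### 5.3 The degenerate waves

Let $N\ge3$, and suppose that one of these three waves is a local minimizer, of mass $m_0$. It is isolated, so 0 is a strict local minimum of $U(\cdot,m_0)$. For every $m$ near $m_0$, the function $U(\cdot,m)$ then has a local minimum near 0. By (11), the wave is a limit of local minimizers of larger mass, and also of local minimizers of smaller mass. This is impossible in each case:

- Near $\Theta_{1,\tau_1^*}$ there are no other local minimizers.
- Near $\Theta_{1,\tau^\sharp}$ there are no standing waves of smaller mass.
- Near $\Theta_*$ the only other local minimizers are the $\Theta_{0,\tau}$, which have smaller mass.

Finally let $N=2$ and $\phi=\Theta_*$. The form (18) is $-(v_1+v_2)^2/|Z|$. On functions odd under exchange of the two edges, $L_+$ is nonnegative with a one-dimensional kernel. On even functions it has index 1 and no kernel, and $dM/d\omega>0$ along the symmetric family $t_j=2/(|Z|\sqrt\omega)$. Hence $k=1$.

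For $m$ slightly below $m_0$, Lemma 10 shows that the only positive wave of mass $m$ is some $\Theta_{0,\tau}$, a strict local minimizer. So on a fixed small interval around 0, the function $U(\cdot,m)$ has exactly one critical point, and it is a local minimum. It is therefore the minimum over that interval. It tends to 0 as $m\uparrow m_0$, so 0 minimizes $U(\cdot,m_0)$ on the interval. Thus $\Theta_*$ is a local minimizer.

Theorem 1 now gives Theorem 3. ∎
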